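\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dvg}{\operatorname{div}}
\newenvironment{state}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newcommand{\head}[1]{\par\smallskip\noindent{\bf #1}\ }

\title{The endpoint decay estimate for minimal graphs\\ and its case of equality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

If a minimal hypersurface resembles a singular cone over many scales, its positive Jacobi fields must decay at a definite rate. On the graph of a solution $u$ of the minimal surface equation (MSE), the function $(1+|Du|^2)^{-1/2}$ is such a field, and its decay forces $|Du|$ to grow.

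Nonlinear entire solutions on $\R^n$ exist exactly when $n\ge8$. The first were found by Bombieri, De~Giorgi and Giusti \cite{BomDG69}, and many more by Simon \cite{Sim89}. Bernstein theorems under growth restrictions are due to Caffarelli, Nirenberg and Spruck \cite{CafNS88}, Nitsche \cite{Nit89}, and Ecker and Huisken \cite{EckH90}. The strongest general result we know of is that of Simon \cite{Sim08}. From a decay lemma for positive supersolutions he deduced that an unbounded gradient must grow in the mean at least like $R^\gamma$, for every
\[
\gamma<\gamma_0=\tfrac{n-3}{2}-\sqrt{\bigl(\tfrac{n-3}{2}\bigr)^2-(n-2)} .
\]
In its full generality that lemma is false at the endpoint. We show here that for minimal graphs the endpoint does hold, and we determine the solutions which attain it.

The main results are stated in \S1. Theorem~1 is a local decay estimate with exponent $\gamma_0$ and a constant independent of the solution. It is proved in \S4, after a study in \S3 of graphs close to a cylinder over a quadratic cone. The linear theory of \S5 then gives the asymptotics of the extremal solutions (\S6) and their uniqueness (\S7). For entire and exterior solutions the outcome is as follows.

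\begin{state}{Theorem.}
Let $n\ge8$, let $\Omega\subset\R^n$ be bounded and open, and let $u$ be a $C^2$ solution of the MSE on $\R^n\setminus\Omega$ with $|Du|$ unbounded. Let $S_R$ be the part of the graph in the ball of radius $R$ about $0\in\R^{n+1}$, and let $\nu_{n+1}=(1+|Du|^2)^{-1/2}$. Then there is $C$ such that, for all large $R$,
\[
R^{-n}\int_{S_R}\nu_{n+1}\,d\mathcal H^n\le CR^{-\gamma_0},\qquad
R^{-n}\int_{S_R}|Du|\,d\mathcal H^n\ge C^{-1}R^{\gamma_0}.
\]
Moreover there is $\epsilon_n>0$, depending only on $n$, such that one of the following holds.
\begin{itemize}
\item[(i)] Both inequalities hold with $\gamma_0+\epsilon_n$ in place of $\gamma_0$.
\item[(ii)] The graph is asymptotic to the cylinder over a quadratic cone, and $|Du(x)|$ is comparable to $|x|^{\gamma_0}$ for all large $x$.
\end{itemize}
For each quadratic cone there is at most one entire graph of type (ii), up to isometries and homotheties of $\R^{n+1}$.
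\end{state}

In particular, the Bombieri--De~Giorgi--Giusti graph is the only entire minimal graph asymptotic to the cylinder over the Simons cone, up to these transformations. No symmetry or growth hypothesis is needed.

The theorem follows from Theorems~2 and~3 below. Its second inequality follows from the first by the Cauchy--Schwarz inequality, since $\mathcal H^n(S_R)$ is comparable to $R^n$.

Besides \cite{Sim08}, we rely on Zhu's eigenvalue rigidity theorem \cite{Zhu18} and on the Liouville theorem of Edelen and Sz\'ekelyhidi \cite{EdeSz24}. The closest other work is \cite{Sim89}, where translated blow-downs as in 3.2 are used, and where upper and lower growth estimates are proved under hypotheses on the tangent cylinder. Those estimates overlap with the information on $|Du|$ in (ii). We do not use them, since uniqueness requires an expansion of $u$ with a power gain in the error. For the solution of \cite{BomDG69} in $\R^8$, a finer expansion was obtained from its symmetry by del~Pino, Kowalczyk and Wei \cite{DelKW11}. Guo \cite{Guo24} applied Zhu's theorem to polynomial solutions. Lemma~3.5 follows the pattern of \cite{AllA81}, \cite{SimS86} and \cite{EdeSp23}, and 5.2(a) is a linear relative of the non-concentration estimates of \cite{Sze20} and \cite{EdeSz24}.

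The number $\epsilon_n$ is obtained by compactness and is not explicit. We prove no upper bound for the growth of the solutions of type (i).

\section{Main Results}

Throughout, $n\ge8$. Points of $\R^{n+1}$ are written $X=(x,y)\in\R^n\times\R$, with $r=|x|$ and $\rho=|X|$. Open balls in $\R^{n+1}$ are written $B_t(X)$, and $B_t=B_t(0)$. For a solution $u$ of the MSE we write $G$ for the graph, $E=\{y<u(x)\}$ for the subgraph, and $S_t=G\cap B_t$. The upward unit normal is $\nu$, the second fundamental form is $A$, the gradient on $G$ is $\nabla$, and
\[
L=\Delta_G+|A|^2,\qquad \phi=\nu_{n+1},\qquad\text{so that } L\phi=0 .
\]
A \emph{supersolution} is a function $v\in W^{1,2}_{\rm loc}$ with $v\ge0$ and $Lv\le0$ weakly. Infima are essential infima, and $L^p$ norms are taken with respect to normalized measure. From now on $\gamma=\gamma_0$ and $\beta=n-3-2\gamma$. Thus
\[
\xi^2-(n-3)\xi+n-2=(\xi-\gamma)(\xi-\gamma-\beta),\qquad 1<\gamma\le2,\qquad \beta\ge1 .\tag*{1.1}
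\]

\begin{state}{Theorem 1 (Endpoint Decay Theorem).}
There is $K=K(n)$ with the following property. Suppose $u$ solves the MSE on $\{|x|<KR\}$, $u(0)=0$, and $|A(0)|^{-1}\le t\le R$. Then every supersolution $v$ on $S_{KR}$ satisfies
\[
\|v\|_{L^p(S_R)}\le C(n,p)\,(t/R)^{\gamma_0}\inf_{S_t}v,\qquad 1\le p<\tfrac n{n-2}.
\]
\end{state}

\head{Remarks: (1)} The choice $v=\phi$ gives the curvature estimate
\[
|A(0)|\le\frac{C(n)}{R}\Bigl(\sup_{S_R}\frac{\sqrt{1+|Du|^2}}{\sqrt{1+|Du(0)|^2}}\Bigr)^{1/\gamma_0}.
\]
The estimate of \cite{EckH90} has exponent $1$ in place of $1/\gamma_0$. By Theorem~2(ii), applied to the examples of \cite{BomDG69}, the exponent $1/\gamma_0$ cannot be lowered for any even $n$.

\head{(2)} There is no such endpoint result in the general setting of \cite[Theorem~2]{Sim08}. For large $r$ on $\R^n$ take $v=r^{-\gamma}\log r$ and $q=-\Delta v/v$. Then $r^2q\to\gamma(n-2-\gamma)$, so the critical exponent of $\Delta+q$ is $\gamma$, but $r^\gamma v$ is unbounded.

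\medskip
For $k,l\ge1$ with $k+l=n-2$, let
\[
V=V_{k,l}=\{(x',x'')\in\R^{k+1}\times\R^{l+1}:l|x'|^2>k|x''|^2\},\qquad \bC=\partial V .
\]
We consider only those $(k,l)$ for which $\bC$ is area minimizing, that is, all pairs if $n\ge9$ and those with $k,l\ge2$ if $n=8$. The sets $gV$, $g\in O(n)$, and their boundaries will be called \emph{quadratic}. Let $\nu_\bC$ be the unit normal pointing into $V$.

Each side of $\bC$ is foliated by the dilates of a smooth minimizing hypersurface $H_\pm$, with $H_+\subset V$ \cite{HarS85}. We scale $H_\pm$ so that near infinity it is the graph over $\bC$ of $\pm r^{-\gamma}(1+o(1))\nu_\bC$. Let $T:\R^n\to\R$ be the function which is homogeneous of degree $1+\gamma$, equals $\pm1$ on $H_\pm$, and vanishes on $\bC$. The level sets of $T$, including $\bC$, are called \emph{leaves}.

\begin{state}{Theorem 2.}
There is $\epsilon_n>0$ such that every exterior solution $u$ with unbounded gradient satisfies exactly one of the following.
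\begin{itemize}
\item[(i)] No tangent cone of $G$ at infinity is a cylinder over a quadratic cone, and $\int_{S_R}\phi\le CR^{n-\gamma_0-\epsilon_n}$ for all large $R$.
\item[(ii)] After a rigid motion of $\R^n$, the unique tangent cone of $E$ at infinity is some $V_{k,l}\times\R$, and there are $a,\delta>0$ such that, as $|x|\to\infty$ and $R\to\infty$,
\[
au=T+O\bigl((|x|+|T|)^{1-\delta}\bigr),\qquad \frac{a|Du|}{|DT|}\to1,\qquad
R^{\gamma_0-n}\int_{S_R}\phi\to a\int_{(\bC\times\R)\cap B_1}r^{-\gamma_0}.
\]
\end{itemize}
\end{state}

Replacing $u$ by $\lambda u(x/\lambda)$ multiplies $a$ by $\lambda^\gamma$. A solution of type (ii) is \emph{normalized} if the rigid motion has been made and $a=1$.

\begin{state}{Theorem 3.}
If $u_1,u_2$ are normalized exterior solutions with the same $(k,l)$, then $u_2-u_1$ has a finite limit at infinity. If both are entire, then $u_2-u_1$ is constant.
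\end{state}

\head{Remark:} Let $u$ be entire. If $|Du|=o((|x|+|u|)^{\gamma_0})$, then Theorem~2 shows that $|Du|$ is bounded, so $u$ is affine. If $|Du|=O((|x|+|u|)^{\mu})$ with $\mu<\gamma_0+\epsilon_n$, then $u$ is affine or of type (ii). Since $u\mapsto-u$ interchanges $k$ and $l$, Theorem~3 leaves at most one graph of type (ii) for each unordered pair $\{k,l\}$. Comparing $u$ with $u\circ g$ shows that a normalized entire solution is invariant under $O(k+1)\times O(l+1)$.

\section{Some preliminaries concerning minimizing cones}

We use freely the standard theory of minimizing boundaries \cite{Giu84}. The subgraph of a solution over $D$ minimizes perimeter in $D\times\R$. Limits of minimizing sets are minimizing, and the convergence is smooth, with multiplicity one, near regular points. A non-flat minimizing cone which is a limit of subgraphs is a vertical cylinder.

Let $\cK$ be the class of open cones $W\subset\R^n$ whose boundary is minimizing and is not a hyperplane. By Allard's theorem $\cK$ is compact in $L^1_{\rm loc}$. We say that $E$ is \emph{$\tau$-close to $W$ at scale $t$} if $|(E\triangle(W\times\R))\cap B_t|\le\tau t^{n+1}$.

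\head{2.1 (Tangent cylinders \cite{Sim87}).} Let $u$ be an exterior solution with unbounded gradient, extended continuously to $\R^n$. Then every sequence $t_j\to\infty$ has a subsequence along which $t_j^{-1}E\to W\times\R$ for some $W\in\cK$.

\head{2.2 (Jacobi fields on $\bC$).} On $\bC$ we have $r^2|A|^2=n-2$. An eigenfunction of the Laplacian on the link, with eigenvalue $\lambda$, gives homogeneous Jacobi fields of the degrees $\xi$ with $\xi(\xi+n-3)=\lambda-(n-2)$. The eigenvalues are
\[
(n-2)\Bigl(\frac{i(i+k-1)}k+\frac{j(j+l-1)}l\Bigr),\qquad i,j\ge0 .
\]
For $i=j=0$ the fields are $r^{-\gamma}$ and $r^{-\gamma-\beta}$. For $i+j=1$ the larger root is $0$, and the fields come from translations. For $i=j=1$ it is $1$, and the fields come from rotations. There is $\theta_0=\theta_0(n)\in(0,1)$ such that no other degree lies in $[-\gamma,1+\theta_0]$.

\head{2.3 (The foliation).} The cone $\bC$ is strictly stable and strictly minimizing. The leaves $H_\pm$ are connected and transverse to the rays from $0$, and their asymptotic formula in \S1 may be differentiated (see \cite{HarS85}, \cite{EdeSp23}, \cite[\S2]{EdeSz24}). On $H_\pm$ we have $|DT|=(1+\gamma)/|x\cdot\nu_{H_\pm}|$. By homogeneity it follows that
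\[
T\in C^1(\R^n\setminus\{0\}),\qquad C^{-1}r^\gamma\le|DT|\le Cr^\gamma,\qquad DT=r^\gamma\nu_\bC\ \text{ on }\bC .
\]
Also $1/|DT|$ is a positive Jacobi field on each leaf.

\medskip
For $W\in\cK$, let $\lambda_1(W)$ be the bottom of the Dirichlet spectrum of $-\Delta-|A|^2$ on the regular part of the link of $\partial W$. Put $\gamma(W)=\frac{n-3}2-\sqrt{(\frac{n-3}2)^2+\lambda_1(W)}$. Zhu \cite[Theorem~1.1]{Zhu18} proved that $\lambda_1(W)\le-(n-2)$, with equality only if $W$ is quadratic. So $\gamma(W)\ge\gamma$ on $\cK$.

\begin{state}{2.4 Lemma.}
The class $\cK$ is the disjoint union of the finitely many orbits $O(n)V_{k,l}$ and a compact set $\cK_*$. There is $\epsilon_n\in(0,1)$ with $\gamma(W)\ge\gamma+2\epsilon_n$ on $\cK_*$.
\end{state}

\head{Proof:} If $W\in\cK$ is close to $V$, its link is a small smooth graph over that of $V$. By 2.2, all Jacobi fields of the latter link come from rotations, so the implicit function theorem gives $W\in O(n)V$. Thus the orbits are open and $\cK_*$ is compact. Test functions supported in the regular part can be transplanted to nearby links, so $\lambda_1$ is upper semicontinuous. It therefore attains its maximum on $\cK_*$, and this maximum is less than $-(n-2)$.

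\medskip
We need three further known results. In the first, $\mathcal A_t$ is the part of the hypersurface in $B_t\setminus B_{t/2}$.

\begin{state}{2.5 Theorem (Simon \cite[Theorems 1, 2 and \S7]{Sim08}).}
Let $\cK'\subset\cK$ be compact and let $\mu<\inf_{\cK'}\gamma(W)$.

(a) There are $\tau,\vartheta\in(0,1)$ such that, if $E$ is minimizing in $B_{2t}$ and $\tau$-close at scale $2t$ to a member of $\cK'$, then $\|v\|_{L^1(\mathcal A_t)}\le\vartheta^\mu\|v\|_{L^1(\mathcal A_{\vartheta t})}$ for every supersolution $v$ on the regular part of $\partial E\cap B_{2t}$.

(b) Let $v$ be a supersolution on an exterior minimal graph, or on the regular part of a minimizing boundary in $\R^{n+1}$, all of whose tangent cones at infinity are cylinders over members of $\cK'$. Then $\|v\|_{L^1(\mathcal A_t)}\le Ct^{-\mu}$ for large $t$.
\end{state}

\begin{state}{2.6 Theorem (Bombieri and Giusti \cite{BomG72}).}
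There is $K(n)$ such that, if $G\ni0$ is a minimizing boundary in $B_{Kt}$ and $v\ge0$ is superharmonic on $S_{Kt}$, then $\|v\|_{L^p(S_t)}\le C(n,p)\inf_{S_t}v$ for $1\le p<\frac n{n-2}$.
\end{state}

\begin{state}{2.7 Theorem (Edelen and Sz\'ekelyhidi \cite{EdeSz24}).}
A nonempty minimizing boundary in $\R^{n+1}$ which lies on one side of $\bC\times\R$ is $H\times\R$ for some leaf $H$.
\end{state}

This is Theorem~1.1 and Remark~1.2 of \cite{EdeSz24}. Their hypothesis, that the density at infinity is less than twice that of $\bC$, holds here. Indeed a tangent cone at infinity lies on one side of $\bC\times\R$, so it equals $\bC\times\R$ by the maximum principle, and it has multiplicity one.

\section{Necks}

Fix $V=V_{k,l}$ and put $\mu_0=\frac12(1+\gamma)\in(1,\gamma)$. In this section and the next, constants depend only on $n$ unless otherwise indicated.

\head{3.1 Definition:} Let $1<R\le\infty$. Let $u$ be continuous on $\{r<R\}$ and solve the MSE on $\{1<r<R\}$, and let $G$ be its graph over the latter set. We call $G$ a \emph{$(\tau,R)$-neck} if, for every $t\in(1,R)$, the subgraph $E$ is $\tau$-close at scale $t$ to a member of $O(n)V$, and $\int_{S_t}\phi\le t^{n-\mu_0}$.

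\medskip
The first lemma describes a neck at all heights, including points very near the axis $\{x=0\}$ compared with their distance from the origin.

\begin{state}{3.2 Lemma.}
Let $G_j$ be $(\tau_j,R_j)$-necks with $\tau_j\to0$. Let $(x_j,y_j)\in G_j$ satisfy $r_j=|x_j|\to\infty$ and $r_j/R_j\to0$. Pass to a subsequence with $r_j^{-1}E_j\to gV\times\R$ and $x_j/r_j\to gx_*$, where $g\in O(n)$. Then
\[
r_j^{-1}\bigl(E_j-(0,y_j)\bigr)\to g\{T>T(x_*)\}\times\R ,
\]
and the boundaries converge smoothly on compact subsets of $\{x\ne0\}$.
\end{state}

\head{Proof:} Suppose $y_j\ge0$; if $y_j\le0$ we argue with complements. Any subsequential limit $E'$ is minimizing in $\{x\neq0\}$. Its perimeter in $\{r<\epsilon,\ |y-y_0|<1\}$ is $O(\epsilon^{n-1})$, so it is minimizing across the axis as well. Its boundary contains $(gx_*,0)$. Since $E_j$ is a subgraph, $E_j-(0,y_j)\subset E_j$, and so $E'\subset gV\times\R$. Now 2.7 identifies $E'$, whose boundary is smooth off the axis.

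\medskip
Hence we can fix $\tau_0$ and $K_0\ge2$ so that the following holds on every $(\tau_0,R)$-neck. If $X\in G$ and $K_0\le r\le R/K_0$, then $G\cap B_{r/4}(X)$, scaled by $1/r$, is smoothly close to a piece of a cylinder over a rotated leaf. These pieces form a compact family, so interior elliptic estimates hold uniformly at scale $r$. At such points
\[
\phi\le\tfrac12,\qquad r|A|\le C,\qquad r|\nabla\phi|\le C\phi,\qquad
\phi(X)\le Cr^{-n}\int_{G\cap B_{r/4}(X)}\phi .\tag*{3.3}
\]
In particular $\phi\le Cr^{-n}\rho^{n-\mu_0}$ if also $\rho\le R/2$.

Writing the MSE as $\dvg\bigl(\sqrt{1-\phi^2}\,Du/|Du|\bigr)=0$, we find that the mean curvature of the level sets of $u$ is
\[
\dvg\bigl(Du/|Du|\bigr)=(1-\phi^2)^{-3/2}\,\nabla y\cdot\nabla\phi .\tag*{3.4}
\]
Let $M=\{x:u(x)=0\}$. On $M$ we have $\rho=r$. So the mean curvature of $M$ is at most $Cr^{-1-\mu_0}$ for $K_0\le r\le R/K_0$, and the next lemma applies with $\kappa=1-\mu_0$.

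\begin{state}{3.5 Lemma.}
Given $\kappa\in(-\gamma,0)$ and $\Lambda>0$, there are $\tau,C>0$ as follows. Suppose $G$ is a $(\tau,R)$-neck, and the mean curvature of $M$ is at most $\Lambda r^{\kappa-2}$ for $K_0\le r\le R/K_0$.

(a) For $4K_0\le t\le R/4K_0$, the set $M\cap\{t/2\le r\le2t\}$ lies within distance $C(1+t(t/R)^{\theta_0})$ of $g\bC$ for some $g\in O(n)$.

(b) If $R=\infty$, there is a congruent copy $\bC'$ of $\bC$ with $\dist(x,\bC')\le Cr^\kappa$ for all large $x\in M$.
\end{state}

\head{Proof:} Let $d(t)$ be the least number such that $M\cap\{t/2\le r\le2t\}$ lies within distance $d(t)$ of a cone $\bC_t=g\bC+c_t$ with $|c_t|\le t/10$. For small $\tau$, this part of $M$ is a small normal graph over $\bC_t$. The congruent copies of $\bC$ form a manifold, whose tangent vectors are the Jacobi fields generated by rigid motions. Hence, for $t\le t'\le2t$, some rigid motion carries $\bC_t$ to $\bC_{t'}$ and displaces each $x$ by at most
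\[
C\bigl(d(t)+d(t')\bigr)(1+|x|/t).\tag{1}
\]
We claim that, for $R<\infty$ and small $\tau$,
\[
d(t)\le C\omega(t),\qquad \omega(t)=t^\kappa+t(t/R)^{\theta_0}.\tag{2}
\]
If not, there are necks with $\tau_j\to0$, and scales $t_j$, such that $d(t_j)/\omega(t_j)\ge\frac12\sup d/\omega\to\infty$. Since $d(t)\le3t$, we have $t_j\to\infty$ and $t_j/R_j\to0$. Put $d_j=d(t_j)$. Then $d_j/t_j\to0$, $t_j^\kappa/d_j\to0$, and $d(st_j)\le2d_j(s^\kappa+s^{1+\theta_0})$.

Sum (1) over the dyadic scales between $t_j$ and $st_j$, using $\kappa<0$ and $\theta_0>0$. For each fixed $s$ and large $j$, this shows that at scale $st_j$ the surface $M_j$ is a normal graph over $\bC_{t_j}$ of height at most $Cd_j(s^\kappa+s^{1+\theta_0})$. Rescale the domain by $t_j$ and divide the height by $d_j$. The mean curvature contributes a term $O(t_j^\kappa/d_j)$ to the resulting equation. By $W^{2,p}$ estimates, a subsequence converges locally in $C^1$ to a Jacobi field $w$ on $\bC$ with $|w|\le C(r^\kappa+r^{1+\theta_0})$.

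By 2.2, $w$ is generated by a rigid motion. Moving $\bC_{t_j}$ accordingly gives $d(t_j)=o(d_j)$, which is absurd. This proves (2).

By (1) and (2), $|c_{2t}-c_t|\le C\omega(t)$. Summation gives $|c_t|\le C(1+t(t/R)^{\theta_0})$, and (a) follows. If $R=\infty$, then (2) holds with every finite $R$, so $d(t)\le Ct^\kappa$. Summing (1) from $t$ to infinity gives (b).

\medskip
We measure the deviation of $G$ from a quadratic cylinder by
\[
\cE=\bigl|r^2|A|^2-(n-2)\bigr|+|x\cdot\nu|/r+\phi .
\]

\begin{state}{3.6 Lemma.}
There are $\theta\in(0,\frac12)$ and $\tau_1,K_1,C>0$ such that on every $(\tau_1,R)$-neck
\[
\cE\le C\bigl(\rho^{-\theta}+(\rho/R)^\theta\bigr)\quad\text{wherever } K_1\le\rho\le R/K_1\text{ and } r\ge\rho^{1-\theta}.
\]
\end{state}

\head{Proof:} Take $\theta=\min\{\theta_0,(\mu_0-1)/n\}$, and let $X$ be such a point. Consider the set of $x'$ with $r/2\le|x'|\le2r$ and $|u(x')|\le2\rho$. On this set 3.3 gives $\phi\le C\rho^{n\theta-\mu_0}\le C/\rho$, so $|Du|\ge\rho/C$.

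Let $(x',y')\in G\cap B_{r/4}(X)$, and follow the gradient line of $u$ from $x'$ towards the level $0$. It reaches $M$ after length at most $C$, and it does not leave the above set if $K_1$ is large. By 3.5(a), $G\cap B_{r/4}(X)$ therefore lies within distance $C(1+r(r/R)^{\theta_0})$ of some $g\bC\times\R$.

Both hypersurfaces are minimal and have bounded geometry at scale $r$. So near $X$ one is a normal graph over the other, with scale-invariant $C^2$ norm at most $C(r^{-1}+(r/R)^{\theta_0})$. Since $\cE$ vanishes on $g\bC\times\R$ and $r^{-1}\le\rho^{-\theta}$, the lemma follows.

\medskip
On any minimal graph $\Delta\rho^2=2n$ and $\Delta r^2=2(n-1+\phi^2)$. Also $|X\cdot\nu|/\rho\le\cE$. With 1.1, a direct calculation gives, for $\psi=r^{-\xi}\rho^\zeta$ with fixed $\xi,\zeta$,
\[
r^2L\psi/\psi=(\xi-\gamma)(\xi-\gamma-\beta)+\zeta(\zeta+n-2-2\xi)\,r^2/\rho^2+O(\cE).\tag*{3.7}
\]

\section{Proof of Theorem 1}

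The bound in 3.6 is summable over dyadic scales, uniformly in $R$. This lets us cross a neck with no loss in the exponent.

\begin{state}{4.1 Lemma.}
There are $K_2,c>0$ such that, if $G$ is a $(\tau_1,R)$-neck with $K_2^2\le R<\infty$ and $v$ is a supersolution on $S_R$, then
\[
v\ge cR^\gamma\inf_{S_R}v\quad\text{on } G\cap\{K_2\le\rho\le2K_2,\ r\ge\rho/2\}.
\]
\end{state}

\head{Proof:} Let $\Lambda$ and $K_*\ge K_1$ be large constants. On $K_*\le\rho\le R/K_*$ put
\[
e_-=(K_*/\rho)^{\theta/2},\qquad e_+=(K_*\rho/R)^{\theta/2},\qquad e=e_++e_-,\qquad s=r/\rho,
\]
so that $e_\pm\le1$, and define
\[
\Psi=r^{-\gamma}\bigl(1+\Lambda(e_+-e_-)-s^{-1/2}e\bigr).
\]
Apply 3.7 with $(\xi,\zeta)=(\gamma,0)$, $(\gamma,\pm\frac\theta2)$ and $(\gamma+\frac12,\frac12\pm\frac\theta2)$. Since $n-2-2\gamma=1+\beta$ and $\beta\ge1$, we obtain
\[
r^{2+\gamma}L\Psi\ge e\Bigl\{\tfrac12\Lambda\theta s^2+s^{-1/2}\bigl(\tfrac14-(1+\beta)s^2\bigr)\Bigr\}-C(\Lambda)\,\cE s^{-1/2}.
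\]
Fix $\Lambda$ so that the expression in braces is at least $\frac18s^{-1/2}$ for all $s\in(0,1]$.

Where $\Psi>0$ we have $s^{-1/2}e<1+\Lambda$. Hence $s>(1+\Lambda)^{-2}(K_*/\rho)^\theta\ge\rho^{-\theta}$ if $K_*$ is large. So 3.6 applies at these points and gives $\cE\le CK_*^{-\theta}e$. Fixing $K_*$ large enough, we conclude that $L\Psi\ge0$ on $\{\Psi>0\}$, and that this set is compactly contained in $S_R$.

On $\rho=K_*$ we have $\Psi\le0$. On $\rho=R/K_*$, positivity of $\Psi$ forces $s>(1+\Lambda)^{-2}$, so $\Psi\le C_0R^{-\gamma}$ there. Put $m=C_0^{-1}R^\gamma\inf_{S_R}v$. On $\{\Psi>0\}$ the function $h=(v-m\Psi)/\phi$ satisfies $\dvg_G(\phi^2\nabla h)\le0$ weakly, and it is non-negative on the boundary. Hence $v\ge m\Psi$.

Finally, if $K_2$ is large and $R\ge K_2^2$, then $e_\pm$ are small on the region in the statement. So $\Psi\ge\frac12r^{-\gamma}$ there, and the lemma follows.

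\head{Proof of Theorem 1:} Scale so that $t=1$, and put $m(s)=\inf_{S_s}v$. This function is non-increasing. By 2.6 and the monotonicity formula, it is comparable to $\|v\|_{L^1(\mathcal A_s)}$ and to $\|v\|_{L^p(S_s)}$ for $s\le R$. So it suffices to cover $[1,R]$ by a bounded number of consecutive intervals $[t_1,t_2]$, on each of which
\[
m(t_2)\le C(t_1/t_2)^\gamma m(t_1).\tag{1}
\]
Note that (1) is trivial when $t_2/t_1$ is bounded.

Fix a small $\tau=\tau(n)$. Call a scale $s$ \emph{good} if $E$ is $\tau$-close to a member of $\cK$ at scale $s$. The ratio $\Theta(s)=s^{-n}\mathcal H^n(S_s)$ is non-decreasing and at most $C(n)$. Since $|A(0)|\ge1$, Allard's theorem shows that for $s\ge s_0(n)$ it exceeds the value for a hyperplane by a definite amount. By compactness, there is thus $\tau'>0$ such that $s$ is good whenever
\[
s_0/\tau'\le s\le\tau'R\qquad\text{and}\qquad\Theta(s/\tau')-\Theta(\tau's)\le\tau'.
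\]
Hence $[1,R]$ splits into a bounded number of intervals, each of which has bounded ratio $t_2/t_1$ or consists of good scales.

Let $[t_1,t_2]$ consist of good scales. The cones attached to comparable scales are $C\tau$-close to each other. So by 2.4, if $\tau$ is small, they all lie in $\cK_*$ or all lie in one orbit $O(n)V$. In the first case (1) follows by iterating 2.5(a) with $\cK'=\cK_*$ and $\mu=\gamma$.

In the second case, iterate 2.5(a) with $\cK'=\cK$ and $\mu=\mu_0$, for the function $\phi\le1$. With 2.6 this gives $\int_{S_s}\phi\le Cs^n(t_1/s)^{\mu_0}$ for $s\in[t_1,t_2]$. Put $t_1'=C't_1$ with $C'$ a large constant. We may assume $t_2/t_1'\ge K_2^2$, and then $G/t_1'$ is a $(\tau_1,t_2/t_1')$-neck. By 4.1, $v\ge c(t_2/t_1)^\gamma m(t_2)$ on a subset of $S_{2K_2t_1'}$ of measure at least $ct_1^n$. By 2.6,
\[
m(t_1)\ge m(2K_2t_1')\ge c(t_2/t_1)^\gamma m(t_2),
\]
which is (1).

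\section{A linear theory at infinity}

Let $u$ be an exterior solution for which one of the cones $W$ in 2.1 is quadratic. Constants may now depend on $u$ and on the parameters involved. The set of all limits in 2.1 is connected, so by 2.4 every such $W$ lies in one orbit $O(n)V$. By 2.5(b), for each $\tau$ the graph $G/t$ is a $(\tau,\infty)$-neck for all large $t$. The same is true for any translate of $G$.

By 3.5(b), after a rigid motion of $\R^n$ we have $\dist(x,\bC)\to0$ as $x\to\infty$ in $M$, and the unique tangent cone of $E$ is $V\times\R$. After a homothety we may also assume that $G$ is a $(\tau_1,\infty)$-neck.

On $G$, $r\to\infty$ if and only if $\rho\to\infty$. So 3.2 applies, with $g$ the identity, to any sequence of points tending to infinity in $G$ (take $G_j=r_j^{-1/2}G$).

Let $\gamma<\sigma<\gamma+\beta/2=\frac{n-3}2$. We write
\[
v\in\cO_\sigma(\mu)\quad\text{if}\quad |v|\le C\rho^\mu(\rho/r)^\sigma\ \text{ near infinity on }G .
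\]
An estimate is said to hold \emph{away from the axis} if, for each $\eta>0$, it holds near infinity on $\{r\ge\eta\rho\}$ with constants depending on $\eta$.

\begin{state}{5.1 Lemma.}
(a) If $H$ is a leaf, and $v$ is a Jacobi field on the regular part of $H\times\R$ with $|v|\le Cr^{-\sigma}$, then $v=0$.

(b) Let $-\gamma-1-\beta<\mu\le\mu'<1-\gamma$. If $v$ is a Jacobi field on the regular part of $\bC\times\R$ with $|v|\le C(\rho^\mu+\rho^{\mu'})(\rho/r)^\sigma$, then $v=br^{-\gamma}$ for a constant $b$. Moreover $b=0$ unless $\mu\le-\gamma\le\mu'$.
\end{state}

\head{Proof:} (a) Let $\Phi=1/|DT|$ if $H\ne\bC$, and $\Phi=r^{-\gamma}+r^{-\gamma-\beta}$ if $H=\bC$. This is a positive Jacobi field. The quotient $v/\Phi$ tends to $0$, uniformly in $y$, as $r\to\infty$ and (if $H=\bC$) as $r\to0$. Suppose $\sup v/\Phi>0$. After translating in $y$ and passing to a limit, we may assume that the supremum is attained. This contradicts the strong maximum principle. The same applies to $-v$.

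(b) Let $\Gamma$ be the link of $\bC\times\R$. The space $L^2(\Gamma)$ has an orthogonal basis consisting of restrictions of homogeneous Jacobi fields $J$. Each $J$ is the product of a field from 2.2, taken with the larger root, and a homogeneous polynomial in $x,y$ depending only on $r^2$ and $y$ (\cite{Sim21}; see \cite[\S2]{EdeSz24}). One of them is $r^{-\gamma}$, and all the others have degree $q\ge1-\gamma$.

On $\Gamma$ we have $|J|+r|\nabla J|\le Cr^{-\gamma}$. By interior estimates, $|v|+r|\nabla v|+r^2|\nabla^2v|\le Cr^{-\sigma}$ locally uniformly in $\rho$. Since $\sigma+\gamma<n-3$, we may differentiate $v_J(\rho)=\int_\Gamma v(\rho\,\cdot)J$ twice and integrate by parts on $\Gamma$. The boundary terms on $\{r=\epsilon\}$ are $O(\epsilon^{n-3-\sigma-\gamma})$, and so they vanish in the limit. It follows that
\[
v_J=c_1\rho^q+c_2\rho^{2-n-q},\qquad 2-n-q\le-\gamma-1-\beta .
\]
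Since $|v_J|\le C(\rho^\mu+\rho^{\mu'})$ on $(0,\infty)$, we get $c_2=0$, and also $c_1=0$ unless $q\in[\mu,\mu']$.

\begin{state}{5.2 Theorem.}
Let $v$ be $C^2$ near infinity on $G$, with $v\in\cO_\sigma(\mu_1)$ and $r^2Lv\in\cO_\sigma(\mu)$, where $\mu<\mu_1$.

(a) If $v=O(\rho^\mu)$ away from the axis, then $v\in\cO_\sigma(\mu)$.

(b) If $[\mu,\mu_1]$ is contained in $(-\gamma-1-\beta,-\gamma)$ or in $(-\gamma,1-\gamma)$, then $v\in\cO_\sigma(\mu)$.

(c) Suppose $-\gamma-1-\beta<\mu<-\gamma\le\mu_1<1-\gamma$. Let $\psi\in\cO_\sigma(-\gamma)$ be a $C^2$ function such that $r^2L\psi\in\cO_\sigma(\mu)$, and such that $r^\gamma\psi$ tends to a nonzero constant away from the axis. Then $v-b\psi\in\cO_\sigma(\mu)$ for some constant $b$.
\end{state}

\head{Proof:} We work on $G\cap\{r\ge r_0\}$ with $r_0$ large. Choose $\mu'>\mu_1$, so close to $\mu_1$ in cases (b) and (c) that the hypotheses on the exponents hold with $\mu'$ in place of $\mu_1$. For large $t$, pick $P_t\in G$ with $y=0$ and $r=t$.

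In cases (a) and (b) put $v_t=v$ and $b_t=0$. In case (c) put $v_t=v-b_t\psi$, with $b_t$ chosen so that $v_t(P_t)=0$. Define
\[
\omega_t(\rho)=\rho^\mu(1+\rho/t)^{\mu'-\mu},\qquad N_t=\sup\frac{|v_t|}{\omega_t(\rho)(\rho/r)^\sigma}.
\]
The quotient tends to $0$ at infinity, so the supremum is attained at some point $X_t=(x_t,y_t)$. Write $r_t=|x_t|$ and $\rho_t=|X_t|$.

It suffices to show that $N_t$ stays bounded as $t\to\infty$. For then $b_t$ is bounded, as we see by evaluating at a fixed point, and we can let $t\to\infty$ along a subsequence. So suppose $N_t\to\infty$ along a sequence. We pass to subsequences without comment.

First, $b_t/N_t\to0$. Indeed in case (c), evaluation at a fixed $P_s$ gives
\[
\limsup_{t\to\infty}|b_t|/N_t\le s^\mu/|\psi(P_s)|,
\]
and the right side tends to $0$ as $s\to\infty$, because $\mu<-\gamma$. Hence $v_t/N_t\to0$ on compact sets, and so $X_t\to\infty$. Also
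\[
r^2|Lv_t|\le o(N_t)\,\omega_t(\rho)(\rho/r)^\sigma .
\]
Thus the rescalings of $v_t/v_t(X_t)$ considered below converge locally in $C^1$ to nonzero Jacobi fields.

Suppose $r_t/\rho_t\to0$. Rescale by $r_t$ about $(0,y_t)$ and use 3.2. On compact sets $\rho/\rho_t\to1$. So the limit is a nonzero Jacobi field on some $H\times\R$ which is bounded by $r^{-\sigma}$. This contradicts 5.1(a).

Therefore $r_t\ge\eta\rho_t$ for some $\eta>0$. In case (a) this already contradicts $N_t\to\infty$. In cases (b) and (c), rescale by $\rho_t$ about the origin. The ratio $\omega_t(s\rho_t)/\omega_t(\rho_t)$ lies between $s^\mu$ and $s^{\mu'}$. So the limit is a nonzero Jacobi field on $\bC\times\R$ to which 5.1(b) applies. In case (b) this is a contradiction.

In case (c) the limit is $b'r^{-\gamma}$ with $b'\ne0$. If $\rho_t/t\to0$ or $\rho_t/t\to\infty$, the above ratio tends to $s^\mu$ or to $s^{\mu'}$ respectively. Since $\mu<-\gamma<\mu'$, this forces $b'=0$. Otherwise the limit vanishes at $\lim P_t/\rho_t$, and again $b'=0$. This contradiction completes the proof.

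\section{Proof of Theorem 2}

If no tangent cylinder is quadratic, apply 2.5(b) with $\cK'=\cK_*$ and $\mu=\gamma+\epsilon_n$, and sum over dyadic annuli. This gives (i). So assume that $G$ is as in \S5. All estimates below are understood near infinity. Put $\sigma_0=\gamma+\frac14$ and $\delta_0=\theta/4$.

\head{Step 1: the leading term of $\phi$.} By 2.5(b) and 3.3, $\phi=O(\rho^\mu)$ away from the axis for every $\mu>-\gamma$. Since $\phi\le1$, 5.2(a) gives $\phi\in\cO_\sigma(\mu)$ for all such $\mu$ and all $\sigma$.

By 3.7, $r^2|Lr^{-\gamma}|\le C\cE r^{-\gamma}$. Where $r\ge\rho^{1-\theta}$ we have $\cE\le C\rho^{-\theta}$ by 3.6. Elsewhere $\cE\le C$ and
\[
r^{-\gamma}=\rho^{-\gamma}(\rho/r)^{\sigma_0}(r/\rho)^{1/4}\le\rho^{-\gamma-\delta_0}(\rho/r)^{\sigma_0}.
\]
So $r^2Lr^{-\gamma}\in\cO_{\sigma_0}(-\gamma-\delta_0)$. By 5.2(c) with $\psi=r^{-\gamma}$, there is $a\ge0$ with
\[
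\phi-ar^{-\gamma}\in\cO_{\sigma_0}(-\gamma-\delta_0).\tag{1}
\]

We claim that $a>0$. If $a=0$, then 5.2(b) gives $\phi\in\cO_{\sigma_0}(-\gamma-\frac74)$, since $\beta\ge1$. Thus $\phi\le C\rho^{-3/2}$, and so $|Du|\ge c|u|^{3/2}$ for large $x$. Now $u$ is unbounded above. Along a gradient line starting where $u$ is large, $u$ would reach $+\infty$ in finite length, which is impossible.

By (1) and 5.2(a),
\[
\phi\in\cO_\sigma(-\gamma)\text{ for all }\sigma,\qquad\text{and so}\qquad \phi\le C\rho^\epsilon r^{-\gamma}\text{ for all }\epsilon>0 .\tag{2}
\]

\head{Step 2: a lower bound.} We show that for each $\epsilon>0$
\[
\phi\ge c\rho^{-\epsilon}r^{-\gamma}.\tag{3}
\]
For $r\ge|y|$ this follows from (1). If it fails for $r\le|y|$, there are heights $y_j$, with $|y_j|\to\infty$, such that the minimum of $r^{\gamma-\epsilon}\phi$ on the compact set $G\cap\{y=y_j,\ r\le|y_j|\}$ is $o(|y_j|^{-\epsilon})$. Let it be attained at $X_j=(x_j,y_j)$. By (1), $|x_j|/|y_j|\to0$.

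Rescale as in 3.2. By the local Harnack inequality, $\phi/\phi(X_j)$ converges to a positive Jacobi field $v$ on the regular part of some $H\times\R$, and $v(x,0)\ge r^{\epsilon-\gamma}$. By the Harnack inequality again, $v\ge cr^{\epsilon-\gamma}$ where $|y|\le r$. This contradicts 2.5(b) on $H\times\R$.

\head{Step 3: the level set $M$.} Interior estimates applied to (1) give
\[
|\nabla(\phi-ar^{-\gamma})|\le Cr^{-1}\rho^{-\gamma-\delta_0}(\rho/r)^{\sigma_0}\le C\rho^{1-\delta_0}r^{-\gamma-2}.
\]
Also $|\nabla y\cdot\nabla r|=\phi|x\cdot\nu|/r\le\phi$. With (2) and $\gamma>1$ we get
\[
|\nabla y\cdot\nabla\phi|\le C\rho^{1-\delta_0}r^{-\gamma-2}.\tag{4}
\]
By 3.4, the mean curvature of $M$ is then $O(r^{-1-\gamma-\delta_0})$. Apply 3.5(b), with $\kappa=1-\gamma-\delta_0$, to $G/t$ for a large $t$. Since $\dist(x,\bC)\to0$ on $M$, the cone $\bC'$ obtained there corresponds to $\bC$ itself. Thus
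\[
\dist(x,\bC)\le Cr^{1-\gamma-\delta_0}\quad\text{on }M .\tag{5}
\]

\head{Step 4: approximate homogeneity.} Consider
\[
Q=X\cdot\nu+\gamma y\phi=x\cdot\nu+(1+\gamma)y\phi=\phi\,\bigl((1+\gamma)u-x\cdot Du\bigr).
\]
Since $L(X\cdot\nu)=0$ and $\Delta y=0$, we have $LQ=2\gamma\nabla y\cdot\nabla\phi$. So (4) gives $r^2LQ\in\cO_\sigma(1-\gamma-\delta_0)$ for all $\sigma$.

Away from the axis, $G$ consists of the points $(z+w(z,y)\nu_\bC(z),y)$ with $z\in\bC$. Put $s=|z|$ and $\chi=-\nu\cdot\nu_\bC$, so that $\chi\to1$ at infinity. Orthogonality of $\nu$ to the $s$- and $y$-derivatives of this parametrization gives
\[
\phi=\chi w_y,\qquad Q=\chi\bigl(sw_s-w+(1+\gamma)yw_y\bigr).
\]
By (1) and (5), integration in $y$ gives $w=O(\rho^{1-\gamma})$. Elliptic estimates then give $\nabla w=O(\rho^{-\gamma})$ and $\nabla^2w=O(\rho^{-1-\gamma})$. In particular $\chi$ and $r/s$ are $1+O(\rho^{-2\gamma})$. Integrating (1) once more, we obtain
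\[
w=ays^{-\gamma}+w',\qquad w'=O(\rho^{1-\gamma-\delta_0}).\tag{6}
\]
By interpolation, $\nabla w'=O(\rho^{-\gamma-\delta_0/2})$. The term $ays^{-\gamma}$ makes no contribution to $Q$. Hence $Q=O(\rho^{1-\gamma-\delta_0/2})$ away from the axis.

As $|Q|\le3\rho$, we can apply 5.2(a) with $\sigma=\gamma+\delta_0/8$. Using also (3) with $\epsilon=\delta_0/8$, and putting $\delta=\delta_0/4$, we conclude that at all large points of $G$
\[
|Q|\le C\rho^{1-\delta}r^{-\gamma},\qquad |(1+\gamma)u-x\cdot Du|\le C(r+|u|)^{1-\delta}.\tag{7}
\]

\head{Step 5: the expansion of $u$.} Along any ray, the function $f=r^{-1-\gamma}u$ satisfies, by (7),
\[
|f'|\le Cr^{-1-\gamma-\delta}+Cr^{-1-(1+\gamma)\delta}|f|^{1-\delta}.
\]
So $f$ is bounded and converges, uniformly in the direction. Thus $\lambda^{-1-\gamma}u(\lambda x)$ converges locally uniformly on $\R^n\setminus\{0\}$ to a continuous function $U$, homogeneous of degree $1+\gamma$.

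Let $m(x)=\sup_{\lambda\ge1}|\lambda^{-1-\gamma}u(\lambda x)-U(x)|$. Integrating the differential inequality from $r$ to $\infty$ gives $m\le Cr^{1-\delta}+C(|U|+m)^{1-\delta}$. Therefore
\[
|u-U|\le C(r+|U|)^{1-\delta}.\tag{8}
\]

To identify $U$, fix $x\neq0$ and apply 3.2 to the points $(jx,u(jx))$. Every $x'\ne0$ on the leaf through $x$ is then a limit of points $x_j'$ with $u(jx_j')=u(jx)$. Hence $U(x')=U(x)$. By homogeneity, $U=c_\pm T$ on $\{\pm T\ge0\}$ for constants $c_\pm$.

At points of $G$ with $y=\pm s$, (6) and 2.3 give $T=ay(1+o(1))$. So (8) forces $c_\pm=1/a$. This proves the expansion in (ii). It also shows that on $G$
\[
|T-ay|\le C\rho^{1-\delta},\qquad \rho\le Cr^{1+\gamma}.\tag{9}
\]

\head{Step 6: the gradient.} Let $X\in G$, and let $H$ be the leaf through $x$. By (9), $T$ oscillates by at most $C(\rho^{1-\delta}+r)$ on $G\cap B_{r/4}(X)$. By 2.3, this set lies within distance $Cr^{-\gamma}(\rho^{1-\delta}+r)=o(r)$ of $H\times\R$. By 3.2 and elliptic estimates,
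\[
\bigl|\nu+DT/|DT|\bigr|\le Cr^{-1-\gamma}(\rho^{1-\delta}+r)\quad\text{at }X .
\]
Now $x\cdot DT=(1+\gamma)T$ and $(1+\gamma)y\phi=Q-x\cdot\nu$. So (7) and (9) give
\[
y\phi|DT|=ay+O(\rho^{1-\delta}+r).
\]
Thus $\phi|DT|\to a$ along any sequence with $r/\rho\to0$. Away from the axis the same limit follows from (1) and 2.3. Hence $a|Du|/|DT|\to1$, and $\phi$ is comparable to $r^{-\gamma}$.

Finally, $\mathcal H^n(S_R\cap\{t\le r\le2t\})\le CRt^{n-1}$ for $t\le R$. So the set $\{r\le\eta R\}$ contributes at most $C\eta^{n-1-\gamma}+o(1)$ to $R^{\gamma-n}\int_{S_R}\phi$. The last assertion of (ii) now follows from (1).

\section{Application to the uniqueness of entire solutions}

We now prove Theorem~3. Let $G_1,G_2$ be the two graphs, and let $\nu,\phi,L$ refer to $G_1$. We may take the same small $\delta>0$ for both. Near infinity on either graph,
\[
|T-y|\le C\rho^{1-\delta},\qquad\rho\le Cr^{1+\gamma}.\tag*{7.1}
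\]

Let $X=(x,y)$ be a large point of one graph. As $x'$ runs over a segment of length $\epsilon r$ centered at $x$ in the direction $DT(x)$, the function $T(x')-T(x)$ takes values beyond $\pm c\epsilon r^{1+\gamma}$. This is much larger than the error in 7.1. Hence the other graph has a point at height $y$ within distance $o(r)$ of $X$.

By 3.2, both graphs are then smoothly close, at scale $r$, to the same cylinder over a leaf. So near infinity $G_2$ is the normal graph over $G_1$ of a function $v$ with
\[
|v|/r+|\nabla v|+r|\nabla^2v|\to0 .
\]
On the segment from $X\in G_1$ to $X+v\nu$, the derivative of $T-y$ has size at least $cr^\gamma$ and has a fixed sign. So 7.1 gives
\[
|v|\le C\rho^{1-\delta}r^{-\gamma},\qquad\text{and hence}\qquad |v|/r\le C\rho^{-\delta}.\tag*{7.2}
\]
Both graphs are minimal, so $Lv$ is quadratic in $v$ and its first two derivatives. By Schauder estimates and 7.2,
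\[
r^2|Lv(X)|\le Cr^{-1}\sup_{G_1\cap B_{r/4}(X)}|v|^2\le C\rho^{-\delta}\sup_{G_1\cap B_{r/4}(X)}|v| .\tag*{7.3}
\]

Take $\sigma=\gamma+\delta/4$. By 7.2, $v\in\cO_\sigma(1-\gamma-\delta)$. By 7.3, $v\in\cO_\sigma(\mu)$ implies $r^2Lv\in\cO_\sigma(\mu-\delta)$. So finitely many applications of 5.2(b) give $v\in\cO_\sigma(-\gamma+\delta/2)$, and then $r^2Lv\in\cO_\sigma(-\gamma-\delta/2)$. Now apply 5.2(c) with $\psi=\phi$. We obtain a constant $b$ with
\[
|v-b\phi|\le C\rho^{-\delta/4}r^{-\gamma}.
\]
Since $\phi$ is comparable to $r^{-\gamma}$, it follows that $v/\phi\to b$ at infinity.

It remains to pass from normal to vertical displacement. Let $X'=X+v\nu=(x',u_2(x'))$, and let $d$ be the signed distance to $G_1$. The gradient of $d$ is the value of $\nu$ at the nearest point of $G_1$, and $|\nabla\phi|\le C\phi/r$. Therefore, for $t$ in any bounded interval,
\[
d(X'-te_{n+1})=v(X)-t\phi(X)\bigl(1+O(1/r)\bigr).
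\]
This vanishes for some $t=b+o(1)$. That is, $u_2(x')-u_1(x')\to b$ as $|x'|\to\infty$.

If $u_1$ and $u_2$ are entire, the maximum principle on large balls gives $u_2-u_1\equiv b$. This proves Theorem~3, and with it the theorem stated in the introduction.

\begin{thebibliography}{BomDG69}\small

\bibitem[AllA81]{AllA81} W.~K. Allard and F.~J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981), 215--265.

\bibitem[BomDG69]{BomDG69} E.~Bombieri, E.~De~Giorgi and E.~Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969), 243--268.

\bibitem[BomG72]{BomG72} E.~Bombieri and E.~Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972), 24--46.

\bibitem[CafNS88]{CafNS88} L.~Caffarelli, L.~Nirenberg and J.~Spruck, \emph{On a form of Bernstein's theorem}, Analyse math\'ematique et applications, Gauthier-Villars, 1988, 55--66.

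\bibitem[DelKW11]{DelKW11} M.~del~Pino, M.~Kowalczyk and J.~Wei, \emph{On De~Giorgi's conjecture in dimension $N\ge9$}, Ann. of Math. 174 (2011), 1485--1569.

\bibitem[EckH90]{EckH90} K.~Ecker and G.~Huisken, \emph{A Bernstein result for minimal graphs of controlled growth}, J. Differential Geom. 31 (1990), 397--400.

\bibitem[EdeSp23]{EdeSp23} N.~Edelen and L.~Spolaor, \emph{Regularity of minimal surfaces near quadratic cones}, Ann. of Math. 198 (2023), 1013--1046.

\bibitem[EdeSz24]{EdeSz24} N.~Edelen and G.~Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, Comm. Pure Appl. Math. 77 (2024); arXiv:2301.05967.

\bibitem[Giu84]{Giu84} E.~Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

\bibitem[Guo24]{Guo24} Y.~Guo, \emph{On polynomial solutions to the minimal surface equation}, arXiv:2404.00115.

\bibitem[HarS85]{HarS85} R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.

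\bibitem[Nit89]{Nit89} J.~C.~C. Nitsche, \emph{Lectures on minimal surfaces, Vol.~1}, Cambridge University Press, 1989.

\bibitem[Sim87]{Sim87} L.~Simon, \emph{Asymptotic behaviour of minimal graphs over exterior domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987), 231--242.

\bibitem[Sim89]{Sim89} L.~Simon, \emph{Entire solutions of the minimal surface equation}, J. Differential Geom. 30 (1989), 643--688.

\bibitem[Sim08]{Sim08} L.~Simon, \emph{A general asymptotic decay lemma for elliptic problems}, Handbook of Geometric Analysis, No.~1, International Press, 2008.

\bibitem[Sim21]{Sim21} L.~Simon, \emph{A Liouville-type theorem for stable minimal hypersurfaces}, Ars Inven. Anal. (2021), Paper No.~5.

\bibitem[SimS86]{SimS86} L.~Simon and B.~Solomon, \emph{Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$}, Invent. Math. 86 (1986), 535--551.

\bibitem[Sze20]{Sze20} G.~Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.

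\bibitem[Zhu18]{Zhu18} J.~J. Zhu, \emph{First stability eigenvalue of singular minimal hypersurfaces in spheres}, Calc. Var. Partial Differential Equations 57 (2018); arXiv:1610.04816.

\end{thebibliography}
\end{document}
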